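\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}
\usepackage{a4wide}
\def\RR{\mathbb R}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\eps{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{Conv}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Elliptic affine spheres in convex cones and\\ the optimal regularity of the Brenier map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two proper convex cones $\cC,\cD\subseteq\RR^n$ are spanned by an affinely-spherical hypersurface of elliptic type and by its polar, whenever $\cC$ is not tangent to the dual cone $\cD^*$ and $\cC\setminus\cD^*$ is not contractible. Such hypersurfaces are the local models for optimal transportation between convex bodies. By measuring the deviation from these models we prove that the Brenier map between any two convex bodies, with positive Dini-continuous densities, has modulus of continuity $Cr\exp(C\sqrt{\log(1/r)})$. This modulus is optimal in every dimension $n\geq3$, already for uniform densities.
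\end{abstract}

\section{Introduction}

Let $n\geq2$ and let $M\subseteq\RR^n$ be a smooth, connected, locally strongly-convex hypersurface. It is {\it affinely-spherical} with center at the origin if all of its affine normal lines pass through the origin. Equivalently, its Gauss curvature is a constant multiple of $\rho^{n+1}$, where $\rho>0$ is the distance of the tangent hyperplane from the origin; see \cite[Proposition 4.5]{K}. The hypersurface is {\it elliptic} when the origin lies on its convex side, and {\it hyperbolic} otherwise. For $x\in M$ let $x^*$ be the normal vector at $x$ that satisfies $\ip{x}{x^*}=1$. These vectors form the {\it polar hypersurface} $M^*$, which is again affinely-spherical.

A {\it proper cone} is a closed convex cone with non-empty interior that contains no line. The dual of a proper cone $\cC$ is the proper cone $\cC^*=\{y\,;\,\ip{x}{y}\geq0\text{ for all }x\in\cC\}$. By Calabi \cite{Cal} and Cheng and Yau \cite{CY}, every proper cone is spanned by a complete hyperbolic affine sphere. In the elliptic case, the only complete examples are ellipsoids. Klartag \cite{K} asked about the reason for this disparity and suggested giving up completeness. He constructed an elliptic {\it affine hemisphere} over any convex body lying in a hyperplane.

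Here we keep the data of the Calabi--Cheng--Yau theorem, namely cones. In the hyperbolic case, the cone spanned by $M$ determines the cone spanned by $M^*$. In the elliptic case we prescribe both.

\begin{definition}\label{def}
Let $\cC,\cD\subseteq\RR^n$ be proper cones.
\begin{enumerate}
\item An elliptic affinely-spherical hypersurface $M$, centered at the origin, ``spans'' the pair $(\cC,\cD)$ if $M$ and $M^*$ are bounded, and the radial projection maps them bijectively onto $S^{n-1}\cap\Int\cC$ and $S^{n-1}\cap\Int\cD$, respectively.
\item The pair $(\cC,\cD)$ is ``tangential'' if there exist non-zero vectors $x\in\cC\cap\cD^*$ and $y\in\cD\cap\cC^*$ with $\ip{x}{y}=0$.
\end{enumerate}
\end{definition}

Thus a pair is tangential when $\cC$ and $\cD^*$ touch a hyperplane along a common ray and from the same side. The non-tangential pairs form an open set, which is dense by smooth approximation and transversality. We do not regard the empty set as contractible.

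\begin{theorem}\label{thm1}
Let $(\cC,\cD)$ be a non-tangential pair of proper cones in $\RR^n$. If $\cC\setminus\cD^*$ is not contractible, then $(\cC,\cD)$ is spanned by an elliptic affinely-spherical hypersurface.
\end{theorem}

For an illustration, let $\cC$ and $\cD^*$ be the cones over $P\times\{1\}$ and $Q\times\{1\}$, for convex bodies $P,Q\subseteq\RR^{n-1}$. The hypotheses say that $P$ and $Q$ have no common outer normal at a common boundary point, and that $P\setminus Q$ is not contractible. The case $P\subseteq\Int Q$ is due to Collins, Firester and Tong \cite{CFT}, whose result also allows homogeneous weights; see also \cite{CTY,CF}. Theorem \ref{thm1} applies as well when $Q\subseteq\Int P$, and when $n=3$ and the two boundaries meet transversally, in at least four points. By the Borsuk--Ulam theorem it applies to every non-tangential pair with $P=-P$ and $Q=-Q$.

Neither hypothesis can be omitted. If $\cC\cap\cD^*=\{0\}$, then by separation some $y\in\Int\cD$ is non-positive on $\cC$, which is incompatible with $\ip{x}{x^*}=1$. In Section \ref{sec6} we find a tangential pair with $\cC\setminus\cD^*=\emptyset$ that is not spanned.

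\medskip
Our second subject is the regularity problem for which these hypersurfaces are the models. Let $K,L\subseteq\RR^n$ be convex bodies, carrying probability measures $\mu$ and $\nu$ with densities $f$ and $g$. We assume that for some $\Lambda\geq1$,
\begin{equation}\label{bounds}
\diam K,\ \diam L\leq\Lambda,\qquad \Lambda^{-1}\leq f\leq\Lambda\ \text{ on }K,\qquad \Lambda^{-1}\leq g\leq\Lambda\ \text{ on }L.
\end{equation}
The {\it Brenier map} $T$ is the unique gradient of a convex function that pushes $\mu$ forward to $\nu$, see \cite{Br}. Write
$$\Osc_T(r)=\sup\{|T(x)-T(x')|\,;\,x,x'\in K,\ |x-x'|\leq r\}.$$
Caffarelli \cite{C3} proved that $T$ is H\"older-continuous up to the boundary. With H\"older densities and sufficiently smooth boundaries, $T$ is continuously differentiable up to the boundary, see Caffarelli \cite{C4}, Chen, Liu and Wang \cite{CLW} and Collins and Tong \cite{CT}. For general convex bodies $T$ need not be Lipschitz. The best bound known to us is $\Osc_T(r)\leq C_\eps r^{1-\eps}$ for every $\eps>0$. It is due to Savin and Yu \cite{SY} for uniform densities in the plane, and to Collins and Tong \cite{CT} for H\"older densities in all dimensions. The next two theorems determine the true modulus for $n\geq3$.

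\begin{theorem}\label{thm2}
Assume (\ref{bounds}), and assume that $f$ and $g$ admit a non-decreasing modulus of continuity $\omega$ with $\int_0^1\omega(t)\,dt/t\leq\Lambda$. Then
$$\Osc_T(r)\leq Cr\exp\left(C\sqrt{\log(1/r)}\right)\qquad\qquad(0<r\leq1/2),$$
where $C$ depends only on $n$ and $\Lambda$.
\end{theorem}

\begin{theorem}\label{thm3}
For $n\geq3$ there exist $c,\Lambda>0$, depending only on $n$, with the following property. Let $r_1,r_2,\ldots\in(0,1/2]$ and let $\eps_1,\eps_2,\ldots\geq0$ satisfy $\sum_k\eps_k\leq1$. Then there exist convex bodies $K,L\subseteq\RR^n$ whose uniform probability measures satisfy (\ref{bounds}), such that
$$\Osc_T(r_k)\geq cr_k\exp\left(c\,\eps_k\sqrt{\log(1/r_k)}\right)\qquad\qquad\text{for all }k.$$
\end{theorem}

The choice $\eps_1=1$ shows that Theorem \ref{thm2} is sharp at every scale, up to the value of $C$. Now take $\eps_k=2^{-k}$ and let $r_k$ decrease rapidly. We see that no function which is $o(\sqrt{\log(1/r)})$ can replace the square root, even if the constants may depend on the two bodies. In particular, the Brenier map need not have modulus $Cr\log^p(1/r)$ for any $p$.

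\medskip
All three proofs rely on the monotonicity formula of Collins and Tong \cite{CT}, who used it to show that blow-ups of $T$ are homogeneous. We derive a version of their formula in Section \ref{sec3}, and then compare its remainder term with the shape of the sections of the potential. The square root of the remainder bounds the rate at which this shape degenerates, and Theorem \ref{thm2} follows. Square-summability over scales is exploited in a similar way in the theory of Ricci limit spaces \cite{CJN}. The same square root also bounds an obstruction of Kazdan--Warner type \cite{KW}, which gives Theorem \ref{thm3}. The proof of Theorem \ref{thm1} is not variational. A topological argument produces a Brenier map that sends the vertex of $\cC$ to the vertex of $\cD$, and in the non-tangential case its blow-up does not degenerate. We leave the following questions open:
\begin{enumerate}
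\item What is the optimal modulus in the plane? Theorem \ref{thm2} holds there, but our examples need three dimensions.
\item Does a power of the logarithm suffice for a fixed pair of polytopes?
\item How many hypersurfaces span a given pair, up to dilation? We make no uniqueness claim, and we do not claim that the topological condition in Theorem \ref{thm1} is always necessary.
\end{enumerate}

A convex body is a compact convex set with non-empty interior, and $B^n$ is the closed Euclidean unit ball. Unless stated otherwise, the letters $c,C,C_1,\gamma$ denote positive constants depending only on $n$ and $\Lambda$. The values of $c$ and $C$ may change from line to line, and $\alpha\approx\beta$ means that $c\beta\leq\alpha\leq C\beta$. We use Caffarelli's interior regularity theorem \cite{C1,C2}: if (\ref{bounds}) holds and $f,g$ are smooth, then $T$ is a smooth diffeomorphism from $\Int K$ onto $\Int L$.

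\section{Sections of the potentials}\label{sec2}

In this section we assume only (\ref{bounds}). The results are essentially those of Caffarelli \cite{C3,C4}, see also Jhaveri and Savin \cite{JS}. We give short proofs of the statements that we need.

By Brenier's theorem there are Lipschitz convex functions $u:K\to\RR$ and $v:L\to\RR$ with
\begin{equation}\label{dual}
u(x)=\max_{y\in L}\,[\ip{x}{y}-v(y)],\qquad v(y)=\max_{x\in K}\,[\ip{x}{y}-u(x)],
\end{equation}
such that $\nabla u$ pushes $\mu$ to $\nu$ and $\nabla v$ pushes $\nu$ to $\mu$. The compact set
$$\Gamma=\{(x,y)\in K\times L\,;\,u(x)+v(y)=\ip{x}{y}\}$$
projects onto $K$ and onto $L$, and it contains $(x,\nabla u(x))$ for almost every $x$. If $(x,y)\in\Gamma$, then $y$ is a subgradient of $u$ at $x$.

To {\it normalize at} $(x_0,y_0)\in\Gamma$ is to translate $K$ by $-x_0$ and $L$ by $-y_0$, to replace $u$ by $u(x_0+x)-u(x_0)-\ip{x}{y_0}$, and to change $v$ in the same manner. This preserves (\ref{bounds}) and (\ref{dual}). After normalizing, $u$ and $v$ are non-negative and vanish at the origin. The {\it sections}
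$$K_h=\{x\in K\,;\,u(x)\leq h\},\qquad L_h=\{y\in L\,;\,v(y)\leq h\}\qquad\qquad(h>0)$$
are convex bodies containing the origin. All statements in Sections \ref{sec2} and \ref{sec3} refer to the normalization at an arbitrary point of $\Gamma$, and they remain true when the roles of $K$ and $L$ are exchanged.

If $(x,y)\in\Gamma$ and $2x\in K$, then
\begin{equation}\label{half}
v(y)\leq\ip{x}{y}\leq u(2x)-u(x)\leq u(2x).
\end{equation}
Hence $\mu(K_h/2)\leq\nu(L_h)$, and by symmetry
\begin{equation}\label{samevol}
\Vol(K_h)\approx\Vol(L_h).
\end{equation}
We recall two classical properties of a convex body $A\subseteq\RR^n$ containing the origin. First, its barycenter $z$ satisfies $z+(A-A)/(n+1)\subseteq A$. Second, the volume of a hyperplane section of $A$ times the width of $A$ in the normal direction is at most $n\Vol(A)$. Thus, for a non-zero linear functional $\ell$ and $t>0$,
\begin{equation}\label{slab}
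\Vol(A\cap\{|\ell|\leq t\})\leq\frac{2nt}{\max_A|\ell|}\Vol(A).
\end{equation}

\begin{lemma}\label{polar}
For $x\in K_h$ and $y\in L_h$ we have $|\ip{x}{y}|\leq C_1h$. Moreover, $\Vol(K_h)\leq Ch^{n/2}$.
\end{lemma}

\begin{proof}
Fix $x\in K_h$. Let $z$ be the barycenter of $K_h$ and set $A=(z+K_h)/4\subseteq K_h/2$. Suppose that $(p,q)\in\Gamma$ with $p\in A$. Then $q\in L_h$ by (\ref{half}). Both points $p\pm x/(4n+4)$ lie in $K_h$, and $q$ is a subgradient at $p$, so $|\ip{x}{q}|\leq(4n+4)h$. Consequently
$$\nu\{q\in L_h\,;\,|\ip{x}{q}|\leq(4n+4)h\}\geq\mu(A)\geq c\Vol(L_h).$$
The first assertion now follows from (\ref{slab}). It says that $L_h/(C_1h)$ is contained in the polar body of $\conv(K_h\cup-K_h)$. By the Santal\'o inequality, $\Vol(K_h)\Vol(L_h)\leq Ch^n$, and we conclude by (\ref{samevol}).
\end{proof}

\begin{lemma}\label{compare}
If $(x,y)\in\Gamma$, then $u(x)\approx v(y)\approx\ip{x}{y}$.
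\end{lemma}

\begin{proof}
Since $\ip{x}{y}=u(x)+v(y)$, it suffices by symmetry to show that $\ip{x}{y}\leq Cu(x)$. Set $s=1/(2C_1+2)$ and $x_1=(1-s)x$, and choose $y_1$ with $(x_1,y_1)\in\Gamma$. Then $s\ip{x}{y_1}\leq u(x)-u(x_1)$, so that
$$v(y_1)\leq\ip{x_1}{y_1}\leq u(x)/s.$$
Normalize at $(x_1,y_1)$. The values of the new potentials at the points corresponding to $0\in K$ and $y\in L$ are, respectively,
$$v(y_1)\leq u(x)/s\qquad\text{and}\qquad v(y)+u(x_1)-\ip{x_1}{y}\leq s\ip{x}{y},$$
where we used that $u(x_1)\leq u(x)$. Lemma \ref{polar}, applied in this normalization, gives
$$(1-s)\ip{x}{y}-u(x)/s\leq\ip{x_1}{y-y_1}\leq C_1\left(u(x)/s+s\ip{x}{y}\right).$$
By the choice of $s$ we obtain $\ip{x}{y}\leq u(x)/s^2$.
\end{proof}

\begin{corollary}\label{holder}
The sections $K_h$ and $L_h$ are contained in $Ch^\gamma B^n$. The set $\Gamma$ is the graph of a homeomorphism $T:K\to L$, and
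\begin{equation}\label{strict}
|x-x'|+|T(x)-T(x')|\leq C\ip{x-x'}{T(x)-T(x')}^\gamma\qquad\qquad(x,x'\in K).
\end{equation}
\end{corollary}

\begin{proof}
Let $x\in K$, and for $0<t<1$ choose $y_t$ with $(tx,y_t)\in\Gamma$. By Lemma \ref{compare}, for almost every $t$,
$$t\frac{d}{dt}u(tx)=\ip{tx}{y_t}=u(tx)+v(y_t)\geq(1+c)u(tx).$$
Therefore $u(tx)\leq t^{1+c}u(x)\leq\Lambda^2t^{1+c}$. With $1-\gamma=1/(1+c)$ we get
\begin{equation}\label{inner}
K_h\supseteq(h/\Lambda^2)^{1-\gamma}K\qquad\qquad(0<h\leq1).
\end{equation}
By (\ref{bounds}), the width of $K$ in any direction is at least $c$. Hence Lemma \ref{polar} shows that $|y|\leq Ch^\gamma$ for $y\in L_h$ and $h\leq1$. For $h\geq1$ this bound is trivial, and the bound for $K_h$ is symmetric. Thus $|x|+|y|\leq C\ip{x}{y}^\gamma$ on $\Gamma$. The point of normalization being arbitrary, the remaining assertions follow.
\end{proof}

\section{The deviation from homogeneity}\label{sec3}

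In this section we work under the assumptions of Theorem \ref{thm2}. We write $y=T(x)$ and set
$$\psi(x)=\ip{x}{y}=u(x)+v(y),\qquad E_h=\{x\in K\,;\,\psi(x)<h\}.$$
Then $E_h\subseteq K_h$ and $T(E_h)\subseteq L_h$, while $\psi\leq h/2$ on $K_h/4$ by (\ref{half}). Since $T$ is monotone, $\psi(tx)/t$ is non-negative and non-decreasing in $t$.

The maps $T$ and $T^{-1}$ preserve null sets, and they are differentiable almost everywhere by Alexandrov's theorem. Hence for almost every $x\in K$ the matrix $H=\nabla^2u(x)$ is positive-definite and $\nabla^2v(y)=H^{-1}$. Define
\begin{equation}\label{abq}
a=\ip{Hx}{x},\qquad b=\ip{H^{-1}y}{y},\qquad q=a+b-2\psi=\ip{H^{-1}(Hx-y)}{Hx-y}.
\end{equation}
The function $q$ is non-negative, and it vanishes when $u$ is $2$-homogeneous. Since $ab\geq\psi^2$,
\begin{equation}\label{aq}
(a-\psi)^2\leq aq.
\end{equation}
By Corollary \ref{holder}, the ratio of two values of $f$ on $K_h$, or of $g$ on $L_h$, is at most $1+\eps(h)$, where $\eps(h)=\Lambda\min\{\omega(Ch^\gamma),\Lambda\}$. Note that $\int_0^1\eps(h)\,dh/h\leq C$.

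\begin{lemma}\label{ray}
Let $W\geq0$ be a continuous function on $\RR^n$, homogeneous of degree $k\geq0$. Then for $0<h\leq1$,
$$\int_{E_h}W(x)(\psi+a)\,d\mu\leq(n+k)(1+\eps(h))\int_{E_h}W(x)(h-\psi)\,d\mu.$$
The same holds with $W(y)$ and $b$ in place of $W(x)$ and $a$.
\end{lemma}

\begin{proof}
Consider a ray from the origin that meets $K$ in the segment $[0,R\theta]$, where $\theta\in S^{n-1}$. The function $\phi(t)=(h-\psi(t\theta))_+$ is non-negative and non-increasing. Hence $\int_t^R|\phi'|\leq\phi(t)$, and by Fubini's theorem
$$\int_0^Rt^{n+k}|\phi'(t)|\,dt\leq(n+k)\int_0^Rt^{n+k-1}\phi(t)\,dt.$$
Almost everywhere we have $\ip{x}{\nabla\psi}=\psi+a$. Multiplying by $W(\theta)$ and integrating over $\theta$, we obtain the inequality for the Lebesgue measure, without the factor $1+\eps(h)$. This factor accounts for the passage to $\mu$. For the last assertion we argue in $L$ and substitute $y=T(x)$.
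\end{proof}

Set
$$I(h)=\int_{E_h}(h-\psi)\,d\mu\approx h\Vol(K_h),\qquad\qquad\delta(h)=\frac1{I(h)}\int_{E_h}q\,d\mu.$$
The following is a form of the monotonicity formula from \cite{CT}.

\begin{proposition}\label{mono}
For $0<h\leq1$ we have $\Vol(K_h)\approx\Vol(L_h)\approx h^{n/2}$. Furthermore,
\begin{equation}\label{square}
\int_0^1\delta(h)\frac{dh}{h}\leq C\qquad\text{and}\qquad\lim_{h\to0}\delta(h)=0.
\end{equation}
\end{proposition}

\begin{proof}
The function $I$ is positive and Lipschitz, and $hI'-I=\int_{E_h}\psi\,d\mu$ for almost every $h$. The sum of the two inequalities of Lemma \ref{ray}, with $W\equiv1$, reads
$$4(hI'-I)+\delta I\leq2n(1+\eps)I.$$
We divide by $4hI$ and integrate, to obtain
$$\log I(1)+\frac14\int_h^1\delta(t)\frac{dt}{t}\leq C+\log\frac{I(h)}{h^{1+n/2}}.$$
Here $I(1)\geq c$ by (\ref{inner}), while $I(h)\leq Ch^{1+n/2}$ by Lemma \ref{polar}. This proves that $I(h)\approx h^{1+n/2}$ and also the integral bound. Finally, $\delta I$ is non-decreasing, and therefore $\delta(h)\leq C\int_h^{2h}\delta(t)\,dt/t\to0$.
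\end{proof}

From (\ref{aq}), Lemma \ref{ray} and the Cauchy--Schwarz inequality,
\begin{equation}\label{euler}
\int_{E_h}|a-\psi|\,d\mu\leq Ch^{1+n/2}\sqrt{\delta(h)}\qquad\qquad(0<h\leq1).
\end{equation}
By John's theorem there is a positive-definite symmetric matrix $A_h$ with
$$\sqrt h\,A_hB^n\subseteq\conv(K_h\cup-K_h)\subseteq\sqrt{nh}\,A_hB^n.$$
This matrix describes the shape of both sections. Indeed, for $0<h\leq1$,
\begin{equation}\label{john}
|A_h^{-1}x|\leq C\sqrt h\ \text{ on }K_h,\qquad|A_hy|\leq C\sqrt h\ \text{ on }L_h,\qquad\det A_h\approx1.
\end{equation}
The second bound is Lemma \ref{polar}, and the third follows from the first two and the volume estimates of Proposition \ref{mono}.

\begin{proposition}\label{shape}
For $0<h\leq1$ we have $\|A_h^{-1}\|\leq C\exp(C\sqrt{\log(1/h)})$.
\end{proposition}

\begin{proof}
Fix $e\in S^{n-1}$, and set $W(x)=\ip{x}{e}^2$ and $J(h)=\int_{E_h}W(h-\psi)\,d\mu$. We have $\max_{K_h}W\approx h|A_he|^2$. By (\ref{slab}), the average of $W$ on $K_h/4$ is comparable to this maximum. Hence
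\begin{equation}\label{J}
J(h)\approx h^{2+n/2}|A_he|^2.
\end{equation}
Lemma \ref{ray} with $k=2$, together with (\ref{euler}) and (\ref{J}), shows that for almost every $h$,
\begin{align*}
2(hJ'-J)=2\int_{E_h}W\psi\,d\mu&\leq(n+2)(1+\eps)J+\int_{E_h}W|a-\psi|\,d\mu\\
&\leq\left(n+2+C\eps+C\sqrt\delta\right)J.
\end{align*}
In other words, $h\frac{d}{dh}\log(J/h^{2+n/2})\leq C\eps+C\sqrt\delta$. We integrate, and use (\ref{square}) and the Cauchy--Schwarz inequality:
$$\log\frac{|A_1e|}{|A_he|}\leq C+C\int_h^1\sqrt{\delta(t)}\,\frac{dt}{t}\leq C+C\sqrt{\log(1/h)}.$$
Since $|A_1e|\geq c$ by (\ref{inner}), and $e$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $r\leq1/\Lambda$. After normalizing, we need to bound $|y|$, where $y=T(x)$ and $|x|\leq r$. Suppose that $|y|\geq r$ and set $h=r|y|\in[r^2,1]$. Then $v(y)\leq\ip{x}{y}\leq h$. By (\ref{john}) and Proposition \ref{shape},
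$$|y|^2\leq Ch\|A_h^{-1}\|^2\leq Cr|y|\exp\left(C\sqrt{\log(1/r)}\right),$$
as required.
\end{proof}

\section{The blow-up at a vertex}\label{sec4}

Suppose that we have normalized at a point of $\Gamma$. The {\it tangent cones} at this point are the closures of $\bigcup_{t>0}tK$ and of $\bigcup_{t>0}tL$. When they are proper and non-tangential, Theorem \ref{thm2} improves to a pointwise Lipschitz bound. For planar polygons, such pointwise bounds were characterized in \cite{CT}.

\begin{proposition}\label{round}
Under the assumptions of Theorem \ref{thm2}, suppose that the tangent cones form a non-tangential pair $(\cC,\cD)$ of proper cones. Then
$$|x|^2\approx|T(x)|^2\approx\psi(x)\qquad\qquad(x\in K),$$
with constants that may depend on $\mu$, $\nu$ and the point of normalization.
\end{proposition}

\begin{proof}
Let $Y\subseteq\Int\cD$ be compact. We first show that for sufficiently small $h$,
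\begin{equation}\label{oblique}
|A_hy|\leq C|A_h(y+\xi)|\qquad\qquad(y\in Y,\ \xi\in\cC^*).
\end{equation}
There is $t>0$ with $tY\subseteq L$, and $0\notin Y$. By (\ref{strict}) and continuity, for small $h$ the ray through any $y\in Y$ contains a point $T(x)$ with $\psi(x)=h$. Rescaling $y$ and $\xi$, we may assume that $y=T(x)$. Since $\ip{x}{\xi}\geq0$, it follows from (\ref{john}) that
$$h\leq\ip{x}{y+\xi}\leq C\sqrt h\,|A_h(y+\xi)|,$$
while $|A_hy|\leq C\sqrt h$. This proves (\ref{oblique}). The same argument applies with $\cC$ and $\cD$ exchanged and with $A_h^{-1}$ in place of $A_h$.

Assume that $\|A_h\|\cdot\|A_h^{-1}\|\to\infty$ along a sequence $h_k\in(0,1]$. By (\ref{inner}), necessarily $h_k\to0$. Denote the eigenvalues of $A_{h_k}$ by $\lambda_{1,k}\geq\ldots\geq\lambda_{n,k}$. Along a subsequence, there is a fixed $j<n$ with $\lambda_{j,k}/\lambda_{j+1,k}\to\infty$, and the orthogonal projections $P_k$ onto the span of the first $j$ eigenvectors converge to the orthogonal projection $P$ onto a subspace $V$. We claim that
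\begin{equation}\label{meet}
V\cap\cC\cap\cD^*\neq\{0\}.
\end{equation}
Consider the non-empty open convex cones $P(\Int\cC^*)$ and $-P(\Int\cD)$ in $V$. If they are disjoint, then a suitably oriented separating vector belongs to $V\cap\cC\cap\cD^*$, and (\ref{meet}) holds. Otherwise their intersection is open and non-empty, so there exist $\xi\in\cC^*$ and $y\in\Int\cD$ with $P\xi=-Py\neq0$. Set $y_k=y-P_k(y+\xi)$. Then $y_k\to y$ and $P_k(y_k+\xi)=0$. For large $k$, inequality (\ref{oblique}) gives
$$\lambda_{j,k}|P_k\xi|\leq|A_{h_k}y_k|\leq C|A_{h_k}(y_k+\xi)|\leq C\lambda_{j+1,k}|y+\xi|,$$
which is impossible. Thus (\ref{meet}) is proven.

Applying this reasoning to $A_{h_k}^{-1}$, we find that $V^\perp\cap\cD\cap\cC^*\neq\{0\}$. Hence the pair $(\cC,\cD)$ is tangential, contrary to our assumption. Since $\det A_h\approx1$, we conclude that $A_h$ and $A_h^{-1}$ are bounded for $h\in(0,1]$. By (\ref{john}) and (\ref{bounds}), both $|x|$ and $|T(x)|$ are at most a constant times $\sqrt{\psi(x)}$. The reverse inequalities follow from $\psi(x)\leq|x||T(x)|$.
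\end{proof}

The link between affinely-spherical hypersurfaces and homogeneous solutions of the Monge--Amp\`ere equation is well known; compare Berndtsson's observation in \cite[Remark 5.12]{K}.

\begin{lemma}\label{dict}
A pair of proper cones $(\cC,\cD)$ is spanned, in the sense of Definition \ref{def}, if and only if there is a smooth, $2$-homogeneous function $F:\Int\cC\to(0,\infty)$ such that
$$\nabla^2F>0,\qquad\det\nabla^2F\equiv{\rm const},\qquad\nabla F(\Int\cC)=\Int\cD,$$
and such that $|x|+|\nabla F(x)|$ is bounded on $\{F=1/2\}$.
\end{lemma}

\begin{proof}
The formula $M=\{F=1/2\}$ matches the smooth, positive, $2$-homogeneous functions on $\Int\cC$ with the smooth radial graphs over $S^{n-1}\cap\Int\cC$. Euler's identities give $\ip{x}{\nabla F}=1$ and $(\nabla^2F)x=\nabla F$ on $M$. Hence $x^*=\nabla F(x)$, and the radial direction is orthogonal to $T_xM$ with respect to $\nabla^2F$. It follows that $\nabla^2F>0$ precisely when $M$ is locally strongly-convex with the origin on its convex side. In this case $\nabla F$ is one-to-one, and the Gauss curvature of $M$ equals
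$$\det\nabla^2F\cdot\frac{\ip{(\nabla^2F)^{-1}\nabla F}{\nabla F}}{|\nabla F|^{n+1}}=\det\nabla^2F\cdot\rho^{n+1},$$
because $\rho=1/|\nabla F|$. The lemma follows.
\end{proof}

\begin{proposition}\label{blow}
Let $(\cC,\cD)$ be a non-tangential pair of proper cones. Let $f$ and $g$ be smooth, positive probability densities on $K=\cC\cap B^n$ and $L=\cD\cap B^n$. If the Brenier map satisfies $T(0)=0$, then $(\cC,\cD)$ is spanned.
\end{proposition}

\begin{proof}
Normalize at $(0,0)$. In this proof the constants may depend on $\mu$ and $\nu$. Set $u_r(x)=u(rx)/r^2$ and $v_r(y)=v(ry)/r^2$. By Proposition \ref{round}, these convex functions are uniformly Lipschitz on bounded sets. Along a sequence $r\to0$ they converge locally uniformly to convex functions $F$ on $\cC$ and $G$ on $\cD$. By Lemma \ref{compare} and Proposition \ref{round}, $F(x)\approx|x|^2$ and $G(y)\approx|y|^2$. The maximizers in the rescaled formulae (\ref{dual}) stay bounded, so
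\begin{equation}\label{FG}
F(x)=\max_{y\in\cD}\,[\ip{x}{y}-G(y)],\qquad G(y)=\max_{x\in\cC}\,[\ip{x}{y}-F(x)].
\end{equation}
Moreover, $\nabla u_r\to\nabla F$ almost everywhere, and $|\nabla u_r(x)|\approx|x|$. The map $\nabla u_r$ pushes $f(rx)dx$ to $g(ry)dy$. Testing on compactly-supported continuous functions, we see that $\nabla F$ pushes the measure $f(0)dx$ on $\cC$ to the measure $g(0)dy$ on $\cD$.

The function $\psi_r(x)=\ip{x}{\nabla u_r(x)}$ is smooth in the interior of $K/r$, and
$$\ip{x}{\nabla\psi_r(x)}-2\psi_r(x)=r^{-2}(a-\psi)(rx).$$
Fix $R>0$. By (\ref{euler}) with $h=CR^2r^2$ and by (\ref{square}), the right-hand side tends to zero in $L^1(\cC\cap RB^n)$. Hence $\ip{x}{\nabla F(x)}$ satisfies Euler's equation of degree two in the sense of distributions, so it is $2$-homogeneous almost everywhere. Integrating along rays, we deduce that $F$ is $2$-homogeneous.

Now (\ref{FG}) gives $G(\nabla F(x))=\ip{x}{\nabla F(x)}-F(x)=F(x)$ almost everywhere. Therefore $\nabla F$ is the Brenier map between the uniform measures on the convex bodies $\{F\leq1/2\}$ and $\{G\leq1/2\}$. By interior regularity it is a diffeomorphism between their interiors, with a constant Jacobian. By homogeneity, $F$ satisfies all of the requirements of Lemma \ref{dict}.
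\end{proof}

\section{Transporting a vertex to a vertex}\label{sec5}

In view of Proposition \ref{blow}, it remains to choose the densities. Let $\cC,\cD$ be proper cones, and set $K=\cC\cap B^n$ and $L=\cD\cap B^n$. For $\alpha,\beta\in\RR^n$ let $\mu_\alpha$ and $\nu_\beta$ be the probability measures on $K$ and $L$ with densities proportional to $e^{\ip{\alpha}{x}}$ and $e^{\ip{\beta}{y}}$. Write $T_{\alpha,\beta}$ for the Brenier map between them.

\begin{proposition}\label{top}
If $\cC\setminus\cD^*$ is not contractible, then $T_{\alpha,\beta}(0)=0$ for some $\alpha,\beta\in\RR^n$.
\end{proposition}

\begin{proof}
Set $U=\cC\setminus\cD^*$ and $\Xi(\alpha,\beta)=T_{\alpha,\beta}^{-1}(0)\in K$. The map $\Xi$ is continuous. Indeed, when $(\alpha,\beta)$ stays bounded, the maps $T_{\alpha,\beta}^{-1}$ are equicontinuous by (\ref{strict}), and their uniform limits are identified by the uniqueness of the Brenier map.

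Assume that $\Xi$ never vanishes. We apply (\ref{strict}) to the points $\Xi(\alpha,\beta)$ and $0$, and find that $\ip{\Xi(\alpha,\beta)}{T_{\alpha,\beta}(0)}<0$. Since $T_{\alpha,\beta}(0)\in\cD$, the map $\Xi$ takes its values in $U$. In particular $U\neq\emptyset$. We will show that for every non-empty compact set $Z\subseteq U$, the inclusion of $Z$ in $U$ is null-homotopic.

For $x\in U$ let $\pi(x)$ be the point of $\cD$ nearest to $-x$. Then $\pi(x)\neq0$ because $x\notin\cD^*$, and $\ip{x}{\pi(x)}=-|\pi(x)|^2$. The unit vectors $\hat x=x/|x|\in K$ and $\hat y=\pi(x)/|\pi(x)|\in L$ depend continuously on $x$. By compactness there is $\eta\in(0,1)$ with
$$\ip{\hat x}{\hat y}\leq-4\eta\qquad\qquad\text{for all }x\in Z.$$
As $t\to\infty$, the measure $\mu_{t\hat x}$ concentrates at $\hat x$, uniformly in $x$. To see this, note that $\ip{p}{\hat x}\leq1-\eta^2/2$ when $p\in K$ and $|p-\hat x|\geq\eta$. On the other hand, $\ip{p}{\hat x}\geq1-\eta^2/4$ on the set $\hat x+(\eta^2/8)(K-\hat x)\subseteq K$, whose volume does not depend on $x$. The same applies to $\nu_{t\hat y}$. We may thus fix $t$ such that for all $x\in Z$,
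$$\mu_{t\hat x}(\hat x+\eta B^n)>1/2\qquad\text{and}\qquad\nu_{t\hat y}(\hat y+\eta B^n)>1/2.$$
Consequently there is $p\in K$ with $|p-\hat x|\leq\eta$, whose image $p'=T_{t\hat x,t\hat y}(p)$ satisfies $|p'-\hat y|\leq\eta$. Denote $\chi(x)=\Xi(t\hat x,t\hat y)$. The monotonicity of the Brenier map gives $\ip{p-\chi(x)}{p'}\geq0$. All of these vectors lie in $B^n$, and hence
$$\ip{\chi(x)}{\hat y}\leq\ip{\chi(x)}{p'}+\eta\leq\ip{p}{p'}+\eta\leq\ip{\hat x}{\hat y}+3\eta<0.$$
Thus $x$ and $\chi(x)$ both belong to the convex set $\{z\in\cC\,;\,\ip{z}{\hat y}<0\}$, which is contained in $U$. The linear homotopy joins the inclusion of $Z$ to the continuous map $\chi$ within $U$. The map $\chi$ factors through $\RR^{2n}$, so it is null-homotopic.

It follows that $U$ is path-connected and that all of its homotopy groups vanish. As a relatively-open subset of $\cC$, the set $U$ is a topological manifold, possibly with boundary, and it has the homotopy type of a CW complex. By Whitehead's theorem $U$ is contractible, a contradiction.
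\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{blow} to the densities provided by Proposition \ref{top}.
\end{proof}

\section{Slowly varying cones}\label{sec6}

In this section we prove Theorem \ref{thm3}. Let $w:\RR\to[1,2]$ be a smooth, non-decreasing function with $w''\leq1$. For $x_1,x_2>0$ set
$$s=\frac12\log\frac{x_1}{x_2},\qquad\qquad\varphi(x_1,x_2)=\sqrt{x_1x_2}\;w(s).$$
The function $\varphi$ is $1$-homogeneous, and $\partial_1^2\varphi$ is a positive multiple of $w''-w\leq0$. Hence $\varphi$ is concave. Let $\cC_w$ and $\cD$ be the proper cones in $\RR^3$ whose interiors are
$$\{x\,;\,x_1,x_2>0,\ |x_3|<\varphi(x_1,x_2)\}\qquad\text{and}\qquad\{y\,;\,y_1,y_2>0,\ |y_3|<\sqrt{y_1y_2}/2\}.$$
For $x\in\cC_w$ and $y\in\cD$ we have $|x_3y_3|\leq(x_1y_1+x_2y_2)/2$, and therefore
\begin{equation}\label{acute}
\frac12(x_1y_1+x_2y_2)\leq\ip{x}{y}\leq\frac32(x_1y_1+x_2y_2).
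\end{equation}
In particular $\cC_w\setminus\cD^*=\emptyset$. The first two coordinate vectors show that the pair is tangential. The flow generated by the matrix $R={\rm diag}(1,-1,0)$ preserves $\cD$, and it moves the boundary of $\cC_w$ inwards at a rate measured by $w'$. The next lemma shows that this forces the sections to degenerate.

\begin{lemma}\label{drift}
Let $K,L\subseteq\RR^3$ be convex bodies that coincide with $\cC_w$ and $\cD$ in the ball $\Lambda^{-1}B^3$, and whose uniform probability measures satisfy (\ref{bounds}). Assume that $w'\geq\kappa>0$ on $[-2S,2S]$, where $S\geq1$. Then $T(0)=0$, and there is $x\in K$ with
$$|x|\geq\exp(-C/\kappa^2)\qquad\text{and}\qquad|T(x)|\geq ce^{2S}|x|.$$
The constants depend only on $\Lambda$.
\end{lemma}

\begin{proof}
By convexity, $K\subseteq\cC_w$ and $L\subseteq\cD$. Hence $\ip{T^{-1}(0)}{T(0)}\geq0$ by (\ref{acute}), and (\ref{strict}) forces $T(0)=0$. We normalize at $(0,0)$. By Corollary \ref{holder} there is $h_0\in(0,1]$, depending only on $\Lambda$, such that $K_h$ and $L_h$ lie in $(2\Lambda)^{-1}B^3$ for $h\leq h_0$. Fix such an $h$. Then every ray of $\cC_w$ contains a point of $K$ at which $\psi=h$.

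For $i=1,2$ denote $X_i=\max_{K_h}x_i$ and $Y_i=\max_{L_h}y_i$. On $K_h\times L_h$ we have $\ip{x}{y}\leq u(x)+v(y)\leq2h$, so $X_iY_i\leq4h$ by (\ref{acute}). Also $\Vol(K_h)\leq4(X_1X_2)^{3/2}$ and $\Vol(L_h)\leq(Y_1Y_2)^{3/2}$. By Proposition \ref{mono}, both $X_1X_2$ and $Y_1Y_2$ are at least $ch$. Together these bounds give
\begin{equation}\label{box}
X_1X_2\approx Y_1Y_2\approx X_1Y_1\approx X_2Y_2\approx h.
\end{equation}
Set $\sigma(h)=\frac12\log(Y_2/Y_1)$. The main step is the implication
\begin{equation}\label{force}
|\sigma(h)|\leq S\qquad\Longrightarrow\qquad\kappa^2\leq C\delta(h).
\end{equation}

The potential $u$ is smooth in $\Int K$. Its Hessian is non-negative and its gradient is bounded, so the Hessian is integrable. Thus $\Phi=(h-\psi)_+$ is continuous on $K$ and belongs to $W^{1,1}(\Int K)$. The same holds for $\Phi\circ T^{-1}$ on $L$. The vector field $x\mapsto Rx$ is divergence-free and tangent to $\partial\cD$. Write $N$ for the outer unit normal of $K$. The divergence theorem in $K$ and in $L$ gives, in the notation of Section \ref{sec3},
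$$\frac1{\Vol(K)}\int_{\partial K}\Phi\ip{Rx}{N}=-\int_{E_h}\ip{Rx}{y+Hx}\,d\mu,\qquad0=-\int_{E_h}\ip{Ry}{x+H^{-1}y}\,d\mu.$$
We subtract these identities. With $z=Hx-y$, the result is
\begin{equation}\label{KW}
-\frac1{\Vol(K)}\int_{\partial K}\Phi\ip{Rx}{N}=\int_{E_h}\left[\ip{Rx}{z}+\ip{Ry}{H^{-1}z}\right]d\mu.
\end{equation}

Let us bound the right-hand side of (\ref{KW}) from above. By Lemma \ref{compare} and convexity, $T(K_h)\subseteq L_{Ch}\subseteq CL_h$. Hence $0\leq\partial_1u\leq CY_1$ in $K_h$. The projection of $K_h$ along the first axis has area at most $CX_2\sqrt h$. Integrating along lines, we get $\int_{K_h}\partial_1^2u\leq CY_1X_2\sqrt h$, and similarly with the indices exchanged. By (\ref{box}),
$$\int_{E_h}\ip{HRx}{Rx}\,d\mu\leq C\sum_{i=1}^2X_i^2\int_{K_h}\partial_i^2u\leq Ch^{5/2}.$$
The same argument in $L$ shows that $\int_{E_h}\ip{H^{-1}Ry}{Ry}\,d\mu\leq Ch^{5/2}$. Recall from (\ref{abq}) that $\ip{H^{-1}z}{z}=q$. By the Cauchy--Schwarz inequality, the right-hand side of (\ref{KW}) is at most $Ch^{5/2}\sqrt{\delta(h)}$.

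We turn to the left-hand side. On each of the two sheets $x_3=\pm\varphi(x_1,x_2)$, the product of $-\ip{Rx}{N}$ and the area element equals
$$(x_1\partial_1\varphi-x_2\partial_2\varphi)\,dx_1dx_2=\sqrt{x_1x_2}\;w'(s)\,dx_1dx_2\geq0.$$
Consider the part of a sheet on which $h/12\leq x_iY_i\leq h/6$ for $i=1,2$. By (\ref{box}), it lies over a rectangle of area at least $ch$, on which $\sqrt{x_1x_2}\geq c\sqrt h$. Moreover $|s-\sigma(h)|\leq1$ there, so $w'(s)\geq\kappa$ if $|\sigma(h)|\leq S$. Write a point $x$ of this part as $x=tx'$, with $t>0$ and $\psi(x')=h$. By (\ref{acute}) we have $x_1'Y_1+x_2'Y_2\geq2h/3$, whence $t\leq1/2$. Thus $x\in K$ and $\psi(x)\leq t\psi(x')\leq h/2$, that is, $\Phi(x)\geq h/2$. We conclude that the left-hand side of (\ref{KW}) is at least $c\kappa h^{5/2}$ when $|\sigma(h)|\leq S$. This proves (\ref{force}).

Note that $\kappa\leq1$, since $w$ takes values in $[1,2]$. By (\ref{square}) and (\ref{force}), there exists $h\in[\exp(-C/\kappa^2),h_0]$ with $|\sigma(h)|>S$. For this $h$, it follows from (\ref{box}) that $X_i\leq C\sqrt h\,e^{-S}$ for some $i\in\{1,2\}$. Let $x$ be a point on the $i$-th axis with $\psi(x)=h$. Then $|x||T(x)|\geq h$ and $|x|\leq X_i$. Hence $|x|\geq h/\Lambda$ and $|T(x)|/|x|\geq h/X_i^2\geq ce^{2S}$.
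\end{proof}

\begin{corollary}
If $w'>0$ everywhere, then the pair $(\cC_w,\cD)$ is not spanned by an elliptic affinely-spherical hypersurface.
\end{corollary}

\begin{proof}
Otherwise, let $F$ be as in Lemma \ref{dict}. Its Legendre transform $G$ satisfies $G\circ\nabla F=F$. The closures of $\{x\in\Int\cC_w\,;\,F(x)\leq1/2\}$ and $\{y\in\Int\cD\,;\,G(y)\leq1/2\}$ are convex bodies that coincide with the two cones near the origin. The Brenier map between their uniform measures is $\nabla F$, and $|\nabla F(x)|/|x|$ is bounded. This contradicts Lemma \ref{drift} for large $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
It suffices to treat $n=3$, since taking the product of both bodies with $[0,1]^{n-3}$ replaces $T$ by $T\times{\rm Id}$. Let $c_0>0$ be a small universal constant, and denote
$$\ell_k=\log(1/r_k),\qquad S_k=c_0\eps_k\sqrt{\ell_k},\qquad\theta(s)=\frac{1+\tanh s}{2}.$$
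Define
$$w(s)=1+\sum_{k\,;\,S_k\geq1}\eps_k\,\theta(s/S_k).$$
This function is smooth and non-decreasing, with $1\leq w\leq2$ and $w''\leq1$. The bodies $K=\cC_w\cap B^3$ and $L=\cD\cap B^3$ satisfy the assumptions of Lemma \ref{drift} with a universal $\Lambda$. By dividing a segment into equal pieces of length at most $r$, we see that
\begin{equation}\label{sub}
\Osc_T(r)\geq\frac{r\,|T(x)-T(x')|}{r+|x-x'|}\qquad\qquad(x,x'\in K).
\end{equation}
Since $T$ maps $K$ onto $L$, this gives $\Osc_T(r_k)\geq cr_k$, which settles the indices with $S_k<1$.

Suppose now that $S_k\geq1$. On $[-2S_k,2S_k]$ we have
$$w'\geq\kappa:=\frac{\theta'(2)\,\eps_k}{S_k}=\frac{\theta'(2)}{c_0\sqrt{\ell_k}}.$$
If $c_0$ is sufficiently small, then $\exp(-C/\kappa^2)\geq r_k$, where $C$ is the constant from Lemma \ref{drift}. That lemma provides a point $x\in K$ with $|x|\geq r_k$ and $|T(x)-T(0)|\geq ce^{2S_k}|x|$. By (\ref{sub}),
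$$\Osc_T(r_k)\geq\frac c2\,r_k\exp\left(2c_0\eps_k\sqrt{\log(1/r_k)}\right),$$
and the theorem is proven.
\end{proof}

\end{document}
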